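\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\introname}{}
\newtheorem*{introthm}{\introname}
\newenvironment{intro}[2]{\renewcommand{\introname}{#1~\ref{#2}}\begin{introthm}}{\end{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Belt}{Belt}
\DeclareMathOperator{\Lag}{Lag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
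\newcommand{\J}{\mathcal{J}}
\newcommand{\id}{\mathrm{id}}

\title{The prime decomposition for moduli spaces of symplectic fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Eliashberg, every symplectic filling of a connected sum of contact $3$-manifolds arises by attaching a Weinstein $1$-handle. We prove that for minimal strong fillings this handle is unique up to contractible choice. Consequently, the moduli space of fillings of a tight contact $3$-manifold is weakly equivalent to that of the disjoint union of its irreducible summands. In particular, $1$-handles do not change the weak homotopy type of the compactly supported symplectomorphism group of a Liouville $4$-manifold. We deduce that this group is weakly contractible for every subcritical Stein surface of finite type, extending theorems of Gromov and Evans, and we establish an Alexander method for Weinstein $4$-manifolds.
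\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Y$ be a closed, cooriented contact $3$-manifold, not necessarily connected. A \emph{filling} of $Y$ is a symplectic $4$-manifold $X$ that is identified, outside a compact set, with the positive end of the symplectisation of $Y$. It is \emph{minimal} if it contains no symplectic sphere of self-intersection $-1$, see Definition~\ref{def:filling}. Completions of Liouville domains and of Stein domains are examples. The automorphisms of a filling form the group $\Symp_c(X)$ of compactly supported symplectomorphisms. Our object of study is the moduli space
\[
\M(Y)=\coprod_{[X]}B\Symp_c(X),
\]
where $X$ runs over the isomorphism classes of minimal fillings of $Y$.

Theorems of Gromov \cite{Gro85} and McDuff \cite{McD90} say that $\M(S^3)$ is weakly contractible. The group $\Symp_c(X)$ has since been determined for several other fillings: for $T^*S^2$ by Seidel \cite{Sei98}, for $S^1\times\R^3$ and $T^*\mathbb{RP}^2$ by Evans \cite{Eva11}, for the $A_n$ Milnor fibres by Evans and Wu \cite{Eva11,Wu14}, and for the rational homology balls $B_{p,q}$ by Adaloglou, Bargall\'o i G\'omez and Hauber \cite{ABH26}. Each of these computations depends on the particular geometry of $X$.

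A result of a different kind, which applies to arbitrary fillings, is due to Eliashberg \cite{Eli90}; see also \cite[Chapter 16]{CE12} and \cite{GNW16}. Suppose that $Y'$ is obtained from $Y$ by a contact surgery of index $1$. This means forming the connected sum of two components, or the connected sum of one component with $S^1\times S^2$. Then every filling of $Y'$ is obtained from a filling of $Y$ by attaching a Weinstein $1$-handle. This is an existence statement. It leaves open whether the filling of $Y$ is unique, and whether the handle can create or destroy symplectomorphisms, or families of them. We settle both questions. Write $X^+$ for the result of attaching the handle to $X$.

\begin{intro}{Theorem}{thm:main}
Let $Y'$ be obtained from $Y$ by a contact surgery of index $1$. Then $X\mapsto X^+$ induces a weak equivalence $\M(Y)\simeq\M(Y')$. That is:
\begin{enumerate}
\item every minimal filling of $Y'$ is isomorphic to $X^+$ for a minimal filling $X$ of $Y$, which is unique up to isomorphism;
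\item for every minimal filling $X$ of $Y$, the filling $X^+$ is minimal and $\Symp_c(X)\to\Symp_c(X^+)$ is a weak equivalence.
\end{enumerate}
\end{intro}

The existence part of (1) is Eliashberg's theorem, and our contribution is the uniqueness together with the equivalence in (2). The latter has no smooth counterpart: Budney and Gabai \cite{BG19} showed that $\pi_0\Diff_c(\R^4)\to\pi_0\Diff_c(S^1\times\R^3)$ is far from surjective.

\begin{ex}
For a boundary connected sum of minimal fillings the theorem gives
\[
\Symp_c(X_1\natural X_2)\simeq\Symp_c(X_1)\times\Symp_c(X_2).
\]
Together with \cite{Sei98}, this shows that $\Symp_c((T^*S^2)^{\natural n})$ is weakly equivalent to the discrete group $\Z^n$ generated by the Dehn twists in the zero sections.
\end{ex}

\subsection*{The space of belts}
The cocore of the $1$-handle is a properly embedded $\R^3$ in $X^+$, and its complement is $X$. In any filling $X'$ of $Y'$ we call an embedding of $\R^3$ a \emph{belt} if it agrees with this cocore at infinity and induces the same $2$-form on $\R^3$. Theorem~\ref{thm:main} is deduced from the following.

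\begin{intro}{Theorem}{thm:belts}
For every minimal filling $X'$ of $Y'$, the space $\Belt(X')$ is weakly contractible.
\end{intro}

Splitting a moduli space by means of a contractible space of hypersurfaces is a technique from $3$-manifold topology. It appears in work of Hatcher \cite{Hat81} and Boyd--Bregman--Steinebrunner \cite{BBS26}, and for contact structures in work of Fern\'andez--Mu\~noz-Ech\'aniz \cite{FME25}. We construct our hypersurfaces by filling a sphere with holomorphic discs, the method of Bedford--Gaveau \cite{BG83}, Gromov \cite{Gro85} and Eliashberg \cite{Eli90}, with the discs normalised as by Geiges--Zehmisch \cite{GZ10}. The resulting hypersurfaces are not yet belts, and we have to correct, in families, both their boundary behaviour and the holonomy of their characteristic foliation. Controlling the characteristics of a hypersurface by a foliation with holomorphic leaves is an idea used by Eliashberg--Polterovich \cite{EP96} in $\R^4$.

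\subsection*{Prime decomposition and Weinstein manifolds}
Iterating Theorem~\ref{thm:main} reduces the study of $\M(Y)$ to the case where each component of $Y$ is irreducible.

\begin{intro}{Corollary}{cor:prime}
If $Y=P_1\sharp\dots\sharp P_n\sharp(S^1\times S^2)^{\sharp g}$ is a prime decomposition of a connected tight contact $3$-manifold, then $\M(Y)\simeq\M(P_1\sqcup\dots\sqcup P_n)$.
\end{intro}

Let $X_g$ be the result of attaching $g$ Weinstein $1$-handles to $\R^4$. Up to symplectomorphism, these are the connected subcritical Stein surfaces of finite type.

\begin{intro}{Corollary}{cor:subcritical}
For all $g\ge0$ the space $\M((S^1\times S^2)^{\sharp g})$ is weakly contractible. In particular, $\Symp_c(X_g)$ is weakly contractible.
\end{intro}

The statement about $\Symp_c(X_g)$ is due to Gromov for $g=0$ and to Evans for $g=1$. To our knowledge it is new for $g\ge2$. It has a consequence for all Weinstein $4$-manifolds, analogous to the fact that a mapping class of a surface with boundary is determined by its effect on a system of arcs.

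\begin{intro}{Theorem}{thm:alexander}
Let $X$ be the completion of a connected Weinstein domain of dimension $4$, built from a subcritical domain by attaching $2$-handles, and let $L\subset X$ be the union of their completed cocores. Then the restriction map from $\Symp_c(X)$ to the space $\Lag(L,X)$ of Lagrangian embeddings that agree with the inclusion outside a compact set is injective on $\pi_0$ and an isomorphism on all higher homotopy groups.
\end{intro}

\subsection*{Outline}
Section~\ref{sec:background} fixes conventions, describes the handle and lists the facts about holomorphic curves that we use. In Section~\ref{sec:discs} we fill the belt sphere with holomorphic discs for an arbitrary family of almost complex structures. In Section~\ref{sec:belts} we turn these fillings into belts and prove Theorem~\ref{thm:belts}. Section~\ref{sec:splitting} contains the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:applications} the applications to Weinstein manifolds.

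\section{Background on families, handles, and holomorphic curves}\label{sec:background}

This section contains the standard material on which the proofs rely. Hamiltonian vector fields are defined by $\iota_{X_F}\omega=dF$.

\subsection{Families and isotopy extension}
Our spaces consist of maps or forms that are prescribed outside a compact set. A \emph{family} in such a space is parametrised smoothly by a compact manifold, and the compact set is required to be independent of the parameter. Homotopy groups are defined using such families. For $\Symp_c(X)$ with its usual direct limit topology these are the ordinary homotopy groups, since continuous families can be smoothed in Weinstein charts.

Thus a space is weakly contractible if, for all $k\ge0$, every family over $\partial D^k$ extends over $D^k$. An inclusion $A\subset A'$ is a weak equivalence if every family over $D^k$ in $A'$ that lies in $A$ near $\partial D^k$ can be deformed into $A$, relative to a neighbourhood of $\partial D^k$.

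\begin{lem}\label{lem:extension}
Let $(X,\omega)$ be a symplectic manifold and $Q$ a manifold without compact components such that $H^1_c(Q;\R)=0$. Let $(b,s)$ range over $D^k\times[0,1]$.
\begin{enumerate}
\item Let $e_{b,s}\colon Q\to X$ be a family of proper embeddings that is independent of $s$ outside a compact set, and such that $e_{b,s}^*\omega$ is independent of $s$. Then there is a family $\psi_{b,s}\in\Symp_c(X)$ with $\psi_{b,s}\circ e_{b,0}=e_{b,s}$.
\item Let $Q\subset X$ be properly embedded. Let $\Phi_{b,s}$ be a family of symplectic embeddings of a neighbourhood of $Q$ into $X$ that are the identity on $Q$, outside a compact set, and for $s=0$. Then there is a family $\psi_{b,s}\in\Symp_c(X)$ that agrees with $\Phi_{b,s}$ near $Q$.
\end{enumerate}
In both cases $\psi_{b,0}=\id$, and $\psi_{b,s}=\id$ for those $b$ for which the given maps do not depend on $s$.
\end{lem}

\begin{proof}
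For (1), consider the covector field $\beta=\omega(\partial_se_{b,s},-)$ along $e_{b,s}$. Its pullback to $Q$ has compact support, and is closed because $\partial_s(e_{b,s}^*\omega)=0$. It is therefore equal to $df$ for a unique compactly supported function $f$. Using a tubular neighbourhood and a cut-off, we construct a compactly supported function $F_{b,s}$ on $X$, linear in $(f,\beta)$, with value $f$ and differential $\beta$ along $e_{b,s}$. Its Hamiltonian vector field equals $\partial_se_{b,s}$ along $e_{b,s}$, so it generates the required isotopy.

For (2), the vector field generating $\Phi_{b,s}$ is symplectic, and it vanishes along $Q$ and outside a compact set. Integrating along the fibres of a thin tubular neighbourhood gives a Hamiltonian for it that vanishes over the complement of a compact subset of $Q$. Cut this off in the normal direction. The resulting flow fixes $Q$, so it agrees with $\Phi_{b,s}$ near $Q$.
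\end{proof}

\subsection{Fillings and the Weinstein 1-handle}\label{subsec:handle}
Choose a contact form $\alpha$ on $Y$, and write $SY=(\R\times Y,e^t\alpha)$ for the symplectisation.

\begin{defn}\label{def:filling}
A \emph{filling} of $Y$ is a symplectic $4$-manifold $(X,\omega)$ without boundary and without compact components, together with a proper symplectic embedding of $[R,\infty)\times Y\subset SY$, for some $R$, such that the complement of $(R,\infty)\times Y$ is compact. We only remember the germ of this embedding as $R\to\infty$, and call it the \emph{end} of $X$. An \emph{isomorphism} is a symplectomorphism that respects these germs, and $\Iso(X_0,X_1)$ is the space of isomorphisms. A filling is \emph{minimal} if it contains no symplectically embedded sphere of self-intersection $-1$.
\end{defn}

We use a completed form of Weinstein's handle \cite{Wei91}. On $\R^4=\C\times\R^2$, with coordinates $z=re^{i\theta}$, $x$ and $y$, put
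\[
\omega=r\,dr\wedge d\theta+dx\wedge dy,\qquad
\lambda=\tfrac12r^2d\theta-x\,dy-2y\,dx,\qquad
Z=\tfrac12r\partial_r-x\partial_x+2y\partial_y .
\]
Then $d\lambda=\omega$ and $\iota_Z\omega=\lambda$. The \emph{core} is $\Gamma=\{z=0,\ y=0\}$ and the \emph{cocore} is
\[
B=\{x=0\}=\C\times\R,\qquad\text{with}\qquad\omega_B:=\omega|_B=r\,dr\wedge d\theta .
\]
For small $c>0$, Darboux's theorem gives embeddings $\iota_\pm$ of $\{|z|^2\le c,\ |y|\le c\}$ into $Y$, with disjoint images and prescribed centres, such that $\iota_\pm^*\alpha=\frac12r^2d\theta\mp dy$. The open set
\[
H=\{\,|x||z|^2<c,\ x^2|y|<c\,\}\subset\R^4
\]
contains $B\cup\Gamma$ and is invariant under the flow of $Z$. The formula
\[
(z,x,y)\longmapsto\big(-\log|x|,\ \iota_{\operatorname{sign}x}(|x|^{1/2}z,\ x^2y)\big)
\]
embeds $H\setminus B$ into $SY$ and pulls $e^t\alpha$ back to $\lambda$. Let $T=SY\cup H$ be the result of gluing along this embedding, so that $T\setminus B=SY$.

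The space of Liouville trajectories in $T\setminus\Gamma$ is a closed contact manifold $Y'$. It consists of the complement of the two centres in $Y$, glued to a neck $\{|z|^2+y^2=1,\ |x|\text{ small}\}$. This is the \emph{contact surgery of index $1$}, and $T\setminus\Gamma=SY'$. The $\R$-coordinates on $SY$ and $SY'$ extend to continuous functions
\[
\tau\colon T\to(-\infty,\infty]\qquad\text{and}\qquad\tau'\colon T\to[-\infty,\infty),
\]
with $\tau^{-1}(\infty)=B$ and $(\tau')^{-1}(-\infty)=\Gamma$. Given $R$, for all large $R'$ we have $\{\tau'\ge R'\}\subset\{\tau>R\}$. The region $\{\tau\ge R,\ \tau'\le R'\}$ is then the usual compact handle cobordism from $Y$ to $Y'$.

\begin{defn}
For a filling $X$ of $Y$, let $X^+$ be obtained by gluing $\{\tau>R\}\subset T$ to $X$ along $(R,\infty)\times Y$, for large $R$. This is a filling of $Y'$, and $X^+\setminus B=X$.
\end{defn}

\begin{lem}\label{lem:neighbourhood}
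Every open subset of $T$ that contains $B\cup\{\tau'\ge R'\}$ for some $R'$ contains $\{\tau\ge R\}$ for some $R$. Hence extension by the identity identifies $\Iso(X_0,X_1)$ with the space of those elements of $\Iso(X_0^+,X_1^+)$ that are the identity near $B$.
\end{lem}

\begin{proof}
The compact sets $\{\tau\ge R,\ \tau'\le R'\}$ decrease as $R\to\infty$, and their intersection lies in $B$.
\end{proof}

\subsection{Holomorphic spheres and discs}\label{subsec:curves}
Let $(W,\omega)$ be a compact symplectic $4$-manifold, $J$ a compatible almost complex structure, and $S^*\subset\partial W$ a totally real open annulus. We consider $J$-holomorphic spheres in the interior of $W$, and $J$-holomorphic discs $u\colon(\D,\partial\D)\to(W,S^*)$. Call a disc \emph{neat} if $u^{-1}(\partial W)=\partial\D$, and $u$ is transverse to $\partial W$ and embeds $\partial\D$. Write $\mu(u)$ for the Maslov index of $(u^*TW,u^*TS^*)$. Intersection numbers of classes in $H_2(W,S^*)$ are defined by moving their boundaries towards opposite ends of the annulus. We use the following facts.

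\begin{itemize}
\item[(H1)] \emph{Positivity and adjunction} \cite[\S2.6 and Appendix E]{MS12}. Consider two curves with different images and disjoint boundaries, each a simple sphere or a neat disc. Their intersection number is non-negative, and it is zero only if they are disjoint. A simple sphere $C$ and a neat disc $u$ satisfy
\[
C\cdot C=c_1(C)-2+2\delta(C),\qquad u\cdot u=\tfrac12\mu(u)-1+2\delta(u),
\]
where $\delta\ge0$ is an integer that vanishes exactly for embeddings. (The proofs for closed curves apply to neat discs, since all singular points are interior.)

\item[(H2)] \emph{Automatic transversality} \cite{HLS97}, \cite[Appendix C]{MS12}. An embedded sphere of self-intersection $-1$ is Fredholm regular. An embedded disc with $\mu=2$ is Fredholm regular, the kernel of its normal Cauchy--Riemann operator is $1$-dimensional, and a non-zero element of this kernel has no zeros on $\D$.

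\item[(H3)] \emph{Gromov compactness} \cite{Gro85,FZ15}. Suppose that $J_n\to J$, and that $u_n$ are $J_n$-holomorphic discs of bounded area with boundaries in a fixed compact subset of $S^*$. Then a subsequence converges to a stable $J$-holomorphic map, a connected union of discs and spheres, whose total class in $H_2(W,S^*)$ is that of $u_n$ for large $n$. If the limit has only one component, then the convergence is $C^\infty$ after reparametrisation. The same holds for sequences of spheres.
\end{itemize}

\section{Filling the belt sphere with holomorphic discs}\label{sec:discs}

Let $X'$ be a filling of $Y'$. We identify its end with $\{\tau'\ge R'\}\subset T$, so that $X'$ contains all of $B$ except for a compact subset. The aim of this section is to replace the missing part by a ball that is foliated by holomorphic discs. As we work with families of any dimension, the construction has to succeed for non-generic almost complex structures, and this is where minimality is used.

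\subsection{A convex domain}
We write $i$ for the complex structure on $\R^4$ with holomorphic coordinates $z$ and $x+iy$.

\begin{lem}\label{lem:domain}
Let $K\subset X'$ be compact. For all large $\rho$ there is a compact domain $W\subset X'$ containing $K$ in its interior, and a compatible almost complex structure $J_\partial$ near $\partial W$, such that:
\begin{enumerate}
\item $\partial W$ lies in the end, is a cross-section of the Liouville flow on $SY'$, and meets $B$ in the sphere $S=\{x=0,\ |z|^2+y^2=\rho^2\}$;
\item near $S$, the domain $W$ is the round ball $\{|z|^2+x^2+y^2\le\rho^2\}$ and $J_\partial=i$;
\item $\partial W$ is strictly $J_\partial$-convex.
\end{enumerate}
\end{lem}

\begin{proof}
Along $S$ the field $Z$ points out of the round ball, and $S$ projects injectively to $Y'$. So near $S$ the round $3$-sphere is the graph in $SY'=\R\times Y'$ of a function on an open subset of $Y'$. The values of this function are large if $\rho$ is large. After shrinking its domain we extend it to a function on $Y'$ with large values, and let $W$ be the compact region bounded by the graph.

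For small $\delta>0$, choose a function $g(x)$ supported in $(-\delta,\delta)$, with $g(x)=x$ near $0$, $|g|\le\delta$ and $g'\le1$. Near $\partial W$, consider the primitive $\lambda'=\lambda+\frac32d(g(x)y)$ of $\omega$. On $\partial W$ the second term is supported in a small neighbourhood of $S$, inside the round part. There the Liouville field of $\lambda'$ is
\[
Z'=\tfrac12r\partial_r+(\tfrac32g-x)\partial_x+(2-\tfrac32g')y\partial_y,
\]
and for $|x|\le\delta$ we have $Z'(r^2+x^2+y^2)\ge r^2+y^2-5\delta^2>0$. Hence $Z'$ points outwards along all of $\partial W$, and $\lambda'$ restricts to a positive contact form. Near $S$ the field $Z'$ is radial, so the kernel of this form is the field of complex tangencies of the round sphere. We can thus choose a compatible $J_\partial$ that preserves the kernel everywhere on $\partial W$ and equals $i$ near $S$. Its Levi form is a positive multiple of $\omega(v,J_\partial v)$, which proves (3).
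\end{proof}

Fix such a domain, and rescale the coordinates and $\omega$ so that $\rho=1$. Let $B_1\subset B$ be the unit ball, so that $S=\partial B_1$. The complement $S^*\subset S$ of the poles $y=\pm1$ is a totally real annulus with coordinates $(\theta,y)$.

Choose a thin closed collar $N\subset W\setminus K$ of $\partial W$, foliated by the level sets of a strictly $J_\partial$-plurisubharmonic function. Let $\J$ be the space of compatible almost complex structures on $W$ that equal $J_\partial$ on $N$. It is contractible. By the maximum principle, non-constant $J$-holomorphic spheres are disjoint from $N$ for all $J\in\J$.

Finally, choose $y_0<1$ so close to $1$ that the two \emph{caps}
\[
\{|z|^2+x^2+y^2\le1,\ \pm y\ge y_0\}
\]
lie in the part of $N$ described in Lemma~\ref{lem:domain}(2). Put $a(y)=\sqrt{1-y^2}$. For $y_0<|y|<1$, the disc $v_y(\zeta)=(a(y)\zeta,0,y)$ is $J$-holomorphic for all $J\in\J$.

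\subsection{Bishop discs}
The \emph{winding number} of a disc $u\colon(\D,\partial\D)\to(W,S^*)$ is the degree of $\theta\circ u|_{\partial\D}$.

\begin{lem}\label{lem:boundary}
Let $J\in\J$, and let $u\colon(\D,\partial\D)\to(W,S^*)$ be a non-constant $J$-holomorphic disc.
\begin{enumerate}
\item The function $\theta\circ u$ has positive derivative along $\partial\D$. If the winding number is $1$, then $u$ is neat.
\item If the winding number is $1$ and $u$ meets a cap in a point with $|y|>y_0$, then $u$ is a reparametrisation of one of the discs $v_y$.
\end{enumerate}
\end{lem}

\begin{proof}
The maximum principle gives $u^{-1}(\partial W)=\partial\D$, and Hopf's boundary lemma shows that $u$ is transverse to $\partial W$. Since $u$ is holomorphic, it follows that $u|_{\partial\D}$ is positively transverse to the complex tangencies $\ker\lambda'$. As $\lambda'|_S=\frac12r^2d\theta$, this proves (1).

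For (2), suppose that $u$ meets the upper cap; the other case is symmetric. On the preimage of the cap, $(x+iy)\circ u$ is holomorphic, and its real part vanishes along $\partial\D$. It extends across $\partial\D$ by Schwarz reflection, and the imaginary part of the extension is invariant under the reflection. The function $y\circ u$ attains a maximum, which is greater than $y_0$. By the open mapping theorem, $(x+iy)\circ u$ is constant near each point where this maximum is attained. The set of such points is therefore open and closed, so it is all of $\D$. Thus $x\circ u=0$, the function $y\circ u$ is constant, and $z\circ u$ is a proper holomorphic map of degree $1$ onto a round disc.
\end{proof}

Let $\Delta\in H_2(W,S^*)$ be the class of the discs $v_y$ with $y<-y_0$. These discs are pairwise disjoint and lie in $N$, and their normal boundary condition is constant. So
\begin{equation}\label{eq:class}
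\Delta\cdot\Delta=0,\qquad\mu(\Delta)=2,\qquad\Delta\cdot A=0\quad\text{for all }A\in H_2(W).
\end{equation}

\begin{defn}
A \emph{Bishop disc} for $J\in\J$ is a $J$-holomorphic disc $u$ in the class $\Delta$, parametrised so that $\theta\circ u$ takes the values $0$, $\pi/2$ and $\pi$ at the points $1$, $i$ and $-1$. Its \emph{height} is $y(u(1))\in(-1,1)$.
\end{defn}

By Lemma~\ref{lem:boundary}(1), every holomorphic disc in the class $\Delta$ is neat and has a unique such parametrisation, which depends smoothly on the disc. By \eqref{eq:class} and (H1), it is embedded.

\begin{lem}\label{lem:compact}
Suppose that $X'$ is minimal. Let $J_n\to J$ in $\J$, and let $u_n$ be Bishop discs for $J_n$ with heights in a compact subset of $(-1,1)$. Then a subsequence converges in $C^\infty$ to a Bishop disc for $J$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:boundary}(2) we may assume that all boundaries lie in $\{|y|\le y_0\}\subset S^*$. Since $\omega|_S=d(\frac12r^2d\theta)$, the quantity
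\[
\int_\D u^*\omega-\int_{\partial\D}u^*(\tfrac12r^2d\theta)
\]
depends only on the class of $u$ in $H_2(W,S^*)$. It vanishes for $v_y$, so each $u_n$ has area at most $\pi$. By (H3) a subsequence has a stable limit. Winding numbers are additive, and are positive for non-constant discs. So the limit has exactly one non-constant disc component $u$, which has winding number $1$ and is neat. It remains to exclude spheres.

Suppose that there are non-constant spheres. Then $\Delta=[u]+A$ with $A=\sum_jm_j[C_j]$, where the $C_j$ are simple spheres with distinct images and $m_j\ge1$. The limit is connected, so each $C_j$ meets $u$ or some other $C_l$. By (H1) and \eqref{eq:class},
\[
m_j\,C_j\cdot C_j=-u\cdot C_j-\sum_{l\ne j}m_l\,C_l\cdot C_j<0 .
\]
The adjunction formula now gives $c_1(C_j)\le1$, with equality only if $C_j$ is an embedded sphere of self-intersection $-1$. As $X'$ is minimal, we have $c_1(C_j)\le0$ for all $j$. Hence $\mu(u)=2-2c_1(A)\ge2$, and adjunction for $u$ gives $u\cdot u\ge0$. On the other hand, $u$ meets some $C_j$, so \eqref{eq:class} gives
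\[
u\cdot u=(\Delta-A)\cdot(\Delta-A)=A\cdot A=-u\cdot A<0 .
\]
This is a contradiction.
\end{proof}

\begin{prop}\label{prop:ball}
Suppose that $X'$ is minimal, and let $J_b$, $b\in D^k$, be a family in $\J$. For each $b$ and each $y\in(-1,1)$ there is a unique Bishop disc $u_{b,y}$ for $J_b$ of height $y$. The formula $f_b(z,y)=u_{b,y}(z/a(y))$ defines a family of embeddings $f_b\colon B_1\to W$ such that:
\begin{enumerate}
\item $f_b$ is the inclusion on $\{|y|>y_0\}$;
\item $f_b^{-1}(\partial W)=S$, and $f_b$ is transverse to $\partial W$;
\item $f_b$ restricts to a diffeomorphism $\sigma_b$ of $S$, whose $\theta$-component $\Theta_b$ satisfies $\partial_\theta\Theta_b>0$ and $\Theta_b(0,y)=0$ on $S^*$;
\item $f_b^*\omega$ is a positive area form on each disc $B_1\cap(\C\times\{y\})$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal B$ be the space of pairs $(b,u)$ with $u$ a Bishop disc for $J_b$. By (H2) it is a manifold, and it submerses onto $D^k$ with $1$-dimensional fibres. A non-zero tangent vector to a fibre is a vector field along $u$ whose normal component vanishes nowhere. At $1\in\D$ this field is tangent to the meridian $\{\theta=0\}\subset S^*$, so the height has non-zero derivative along the fibre. The map $\mathcal B\to D^k\times(-1,1)$ that records $b$ and the height is therefore a local diffeomorphism. It is proper by Lemma~\ref{lem:compact}, and hence a covering. By Lemma~\ref{lem:boundary}(2) it has exactly one sheet over heights $y<-y_0$, so it is a diffeomorphism.

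Thus $u_{b,y}$ exists, is unique, and depends smoothly on $(b,y)$. By Lemma~\ref{lem:boundary}(2) it equals $v_y$ whenever $|y|>y_0$. This proves (1), and shows that $f_b$ extends smoothly to the poles. Each $u_{b,y}$ is a neat holomorphic embedding, which gives (2) and (4). As the normal component of $\partial_yu_{b,y}$ has no zeros, $f_b$ is an immersion. Its restriction $\sigma_b\colon S\to S$ is then a local diffeomorphism of the $2$-sphere, hence a diffeomorphism. The rest of (3) follows from Lemma~\ref{lem:boundary}(1) and the normalisation.

In particular, $u_{b,y}$ and $u_{b,y'}$ have disjoint boundaries for $y\ne y'$. Their intersection number is $\Delta\cdot\Delta=0$, so they are disjoint by (H1). Hence $f_b$ is injective.
\end{proof}

\section{The space of belts}\label{sec:belts}

We now prove that the space of belts is weakly contractible. We first treat a larger space, which is defined by an open condition and is accessible to Proposition~\ref{prop:ball}.

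\begin{defn}
Let $X'$ be a filling of $Y'$, and let $e\colon B\to X'$ be an embedding that agrees, outside a compact set, with the inclusion of $B$ into the end of $X'$. We call $e$ a \emph{sliced belt} if $e^*\omega$ is a positive area form on every slice $\C\times\{y\}$, and a \emph{belt} if $e^*\omega=\omega_B$. The space of belts is denoted by $\Belt(X')$.
\end{defn}

\subsection{Sliced belts}

\begin{prop}\label{prop:sliced}
If $X'$ is minimal, then the space of sliced belts in $X'$ is weakly contractible.
\end{prop}

\begin{proof}
Let $e_b$ be a family of sliced belts over $\partial D^k$, which is empty if $k=0$. Extend it radially to a closed collar $P$ of $\partial D^k$. We will extend it from $P$ to $D^k$.

\emph{Step 1: the interior.} Choose a round ball $B_0\subset B$ outside of which all $e_b$ are the inclusion. Apply Lemma~\ref{lem:domain} to $K=\bigcup_be_b(B_0)$, with $\rho$ larger than the radius of $B_0$, and rescale as in Section~\ref{sec:discs}. Take $N$ so thin that $J_\partial=i$ near $B\cap N$.

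For $b\in P$, the tangent planes to the slices of $e_b$ form a symplectic subbundle of $TW$ along $e_b(B_1)$. Give it the complex structure $(e_b)_*i$, which is compatible with $\omega$ because it induces the symplectic orientation. Choose a compatible complex structure on the symplectic complement that is standard over $N$, and extend the sum to some $J_b\in\J$. These choices are contractible, so they can be made smoothly in $b\in P$. Since $\J$ is contractible, the family $J_b$ extends over $D^k$.

Let $f_b\colon B_1\to W$ be the embeddings of Proposition~\ref{prop:ball}. For $b\in P$, the map $\zeta\mapsto e_b(a(y)\zeta,y)$ is a Bishop disc for $J_b$ of height $y$. By uniqueness, $f_b=e_b|_{B_1}$ for these $b$.

\emph{Step 2: the exterior.} On $S^*$, factor $\sigma_b=\sigma_b''\circ\sigma_b'$ with
\[
\sigma_b'(\theta,y)=(\Theta_b(\theta,y),y),\qquad\sigma_b''(\theta,y)=(\theta,\eta_b(\theta,y)).
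\]
Both factors are diffeomorphisms that are the identity for $|y|\ge y_0$, so $\partial_y\eta_b>0$. Lift $\Theta_b$ to a real-valued function of $\theta\in\R$ with $\Theta_b(0,y)=0$. Interpolating linearly from $\Theta_b$ to $\theta$, and from $\eta_b$ to $y$, gives diffeomorphisms $\sigma_b^t$ with $\sigma_b^0=\sigma_b$ and $\sigma_b^1=\id$. They are the identity for $|y|\ge y_0$, and their $\theta$-components have positive $\theta$-derivative.

Put $s=|z|^2+y^2-1$, and use $(s,\theta,y)$ as coordinates on $B$ away from $z=0$. In these coordinates $\omega_B=\frac12(ds-2y\,dy)\wedge d\theta$. Let $\kappa\colon\R\to[0,1]$ be smooth, equal to $0$ near $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\ell>0$, define a compactly supported diffeomorphism $g_b$ of $\{s\ge0\}\subset B$ by
\[
g_b(s,\theta,y)=\big(s,\ \sigma_b^{\kappa(s/\ell)}(\theta,y)\big)
\]
for $|y|<1$, and as the identity for $|y|\ge y_0$. If we write $g_b=(s,\Theta,\Lambda)$, then the restriction of $g_b^*\omega_B$ to a slice is
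\[
\tfrac12\big(\partial_\theta\Theta-2\Lambda(\partial_s\Lambda\,\partial_\theta\Theta-\partial_\theta\Lambda\,\partial_s\Theta)\big)\,ds\wedge d\theta .
\]
Here $\partial_\theta\Theta$ has a positive lower bound independent of $\ell$, and the remaining term is $O(1/\ell)$. We fix $\ell$ so large that the form is positive for all $b$.

The set $\{s\ge0\}\subset B$ lies in $X'$ and meets $W$ only in $S$. So $f_b$ and $g_b$ fit together to a continuous injection $B\to X'$, which is a sliced belt except for a corner along $S$.

\emph{Step 3: smoothing the corner.} The formula for $g_b$ also makes sense for small negative $s$. Near $S$, both $f_b$ and $g_b$ take values in the chart $H\subset\R^4$. For small $\varepsilon>0$, choose a logarithmic cut-off function $\chi\colon\R\to[0,1]$ with $\chi=0$ on $(-\infty,-\varepsilon]$, $\chi=1$ near $[0,\infty)$, and $|s\chi'(s)|\le\varepsilon$. Let $\tilde e_b$ be $f_b$ for $s\le-\varepsilon$, be $g_b$ for $s\ge0$, and be
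\[
(1-\chi(s))f_b+\chi(s)g_b
\]
in between. This map is smooth, and it is the inclusion for $|y|\ge y_0$.

The maps $f_b$ and $g_b$ agree on $S$, so $f_b-g_b=O(s)$. Hence, in the region of interpolation, $\partial_\theta\tilde e_b$ and $\partial_y\tilde e_b$ are within $O(\varepsilon)$ of $\partial_\theta\sigma_b$ and $\partial_y\sigma_b$. Likewise, $\partial_s\tilde e_b$ is within $O(\varepsilon)$ of a convex combination $v$ of the values of $\partial_sf_b$ and $\partial_sg_b$ on $S$. Every such $v$ points out of $W$ and satisfies $\omega(v,\partial_\theta\sigma_b)>0$, because these conditions are convex and hold for the two given vectors. So for small $\varepsilon$ the map $\tilde e_b$ is an immersion that is positive on slices.

The same estimates show that each point of $S$ has a convex coordinate neighbourhood, independent of $b$ and of small $\varepsilon$, on which $d\tilde e_b$ takes values in a convex set of injective linear maps. Integrating along segments, we see that $\tilde e_b$ is injective on this neighbourhood. As $\varepsilon\to0$, the maps $\tilde e_b$ converge uniformly to the injections from Step 2, and they differ from them only on $\{-\varepsilon\le s\le0\}$. By compactness, all $\tilde e_b$ are injective once $\varepsilon$ is small.

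Thus $\tilde e_b$ is a family of sliced belts over $D^k$. For $b\in P$ we have $\sigma_b=\id$ and $g_b=\id$, and $f_b=e_b$ is the inclusion near $S$. So $\tilde e_b=e_b$ for these $b$.
\end{proof}

\subsection{Removing the holonomy}
Let $e$ be a sliced belt that is the inclusion outside $\{|z|<R,\ |y|<R\}$. The kernel of $e^*\omega$ is transverse to the slices, so it is spanned by a unique vector field $V$ with $dy(V)=1$. This field equals $\partial_y$ outside a compact set, and is therefore complete. Let $\Psi_e(z,y)$ be the image of $(z,-R)$ under its flow for time $y+R$. Then $\Psi_e$ is a diffeomorphism of $B$ that preserves $y$, is independent of $R$, and is the identity where $y\le-R$ or $|z|\ge R$. The form $\Psi_e^*e^*\omega$ is closed, has $\partial_y$ in its kernel, and equals $\omega_B$ for $y\le-R$. Hence
\begin{equation}\label{eq:straight}
\Psi_e^*e^*\omega=\omega_B .
\end{equation}
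For $y\ge R$ we have $\Psi_e(z,y)=(h_e(z),y)$, and we call $h_e\in\Symp_c(\C)$ the \emph{holonomy} of $e$. If $h_e=\id$, then $\Psi_e$ has compact support and $e\circ\Psi_e$ is a belt by \eqref{eq:straight}. If $e$ is already a belt, then $\Psi_e=\id$.

\begin{thm}\label{thm:belts}
For every minimal filling $X'$ of $Y'$, the space $\Belt(X')$ is weakly contractible.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:sliced}, a family of belts over $\partial D^k$ extends to a family $e_b$ of sliced belts over $D^k$, and we may assume that $e_b$ is a belt for $b$ near $\partial D^k$. It is enough to modify the family, away from $\partial D^k$, so that its holonomies $h_b$ become trivial. The belts $e_b\circ\Psi_{e_b}$ are then the required extension.

The group $\Symp_c(\C)$ is weakly contractible, by Smale's theorem \cite{Sma59} and Moser's argument. So there is a family of paths $h_{b,t}$ in $\Symp_c(\C)$ from $\id$ to $h_b^{-1}$, which are stationary for $t$ near $0$ and $1$, and constant for $b$ near $\partial D^k$. As $H^1_c(\C;\R)=0$, these paths are generated by unique compactly supported Hamiltonians $G_b(z,t)$. For large $m$, the map $e_b$ is the inclusion on $\C\times[m,2m]$. We replace it there by the graph
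\[
(z,y)\longmapsto\big(z,\ x_b(z,y),\ y\big),\qquad x_b(z,y)=\tfrac1m\,G_b\big(z,\tfrac ym-1\big),
\]
in the coordinates of Section~\ref{subsec:handle}.

We check that this defines an embedding into $X'$. On the modified part, $|z|$ is bounded, $|x|=O(1/m)$ and $y\le2m$, so this part lies in $H$ for large $m$. The Liouville flow for time $-\frac12\log m$ sends $(z,x,y)$ to $(m^{-1/4}z,m^{1/2}x,y/m)$. It therefore carries the modified part into a compact subset of $H\setminus\Gamma$ that does not depend on $m$. Thus $\tau'\ge\frac12\log m-O(1)$ on the modified part. For large $m$ it lies in the end of $X'$, and it misses the images of the compact set on which the $e_b$ differ from the inclusion. Being a graph, it also misses the rest of $B$.

On $\C\times[m,2m]$ the new embedding pulls $\omega$ back to $\omega_B+dx_b\wedge dy$. This form is positive on slices, and its kernel is spanned by $\partial_y+v$, where $v$ is the Hamiltonian vector field of $x_b(-,y)$ on $\C$. The flow from $y=m$ to $y=2m$ is thus $h_{b,1}=h_b^{-1}$, and the new holonomy is $h_b^{-1}\circ h_b=\id$. For $b$ near $\partial D^k$ we have $G_b=0$, so nothing has changed there.
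\end{proof}

\subsection{Collars}
A \emph{collar} of a belt $e$ is an extension of $e$ to a symplectic embedding of a neighbourhood of $B\subset H$ that agrees with the inclusion into the end outside a compact set. The next lemma parametrises germs of collars by a non-empty convex set.

\begin{lem}\label{lem:collar}
Let $e$ be a belt. Let $F$ be a function defined near $e(B)$, with $F\circ e=y$ and with $F=y$ outside a compact set, and let $\phi^F_x$ be its Hamiltonian flow. Then
\[
\Phi^F(z,x,y)=\phi^F_x(e(z,y))
\]
defines a collar of $e$ on a small neighbourhood of $B$. Every collar $\Phi$ agrees near $B$ with $\Phi^F$ for $F=y\circ\Phi^{-1}$.
\end{lem}

\begin{proof}
The flow preserves $F$ and $\omega$. So $F\circ\Phi^F=y$, and the form $(\Phi^F)^*\omega$ is invariant under $\partial_x$ and has contraction $dy$ with $\partial_x$. It restricts to $\omega_B$ on $B$, so it equals $\omega_B+dx\wedge dy$. Hence $\Phi^F$ is a symplectic immersion. It restricts to a proper embedding of $B$, and so it embeds a neighbourhood of $B$. The remaining claims hold because the Hamiltonian vector field of $y$ is $\partial_x$.
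\end{proof}

\section{The splitting theorem}\label{sec:splitting}

In this section we deduce the main theorem from the contractibility of the space of belts. To apply Theorem~\ref{thm:belts} to $X^+$ we first need to know that it is minimal. The proof uses McDuff's argument \cite{McD90} for the persistence of exceptional spheres.

\begin{lem}\label{lem:minimal}
A filling $X$ of $Y$ is minimal if and only if $X^+$ is minimal.
\end{lem}

\begin{proof}
One direction is clear, as $X\subset X^+$. For the other, let $E\subset X^+$ be a symplectic sphere of self-intersection $-1$. Apply Lemma~\ref{lem:domain} to $X'=X^+$ and $K=E$, and choose $J_0\in\J$ making $E$ holomorphic. By (H2) the sphere survives small perturbations of $J_0$, so we may take $J_0$ to be generic.

In $X^+$ the discs $v_y$ are defined for all $y\in(-1,1)$, and they fill $B_1$ apart from its poles. Choose $J_1\in\J$ equal to $i$ along $B_1$, so that all of these discs are holomorphic. By \eqref{eq:class} and (H1), non-constant $J_1$-holomorphic spheres are disjoint from $B_1$. They thus lie in the open set $W\setminus(B_1\cup N)\subset X$, on which $J_1$ is unconstrained. So $J_1$ may also be taken to be regular for all simple spheres.

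Join $J_0$ to $J_1$ by a generic path $J_t$ in $\J$. Simple spheres with $c_1\le0$ have index $2c_1-2\le-2$, so they do not occur along the path. As $c_1(E)=1$, it follows from (H3) that the set of $t$ for which $[E]$ has a $J_t$-holomorphic representative is closed. Such a representative is simple, hence embedded by (H1), so this set is open by (H2). At $t=1$ we obtain a symplectic sphere of self-intersection $-1$ in $X$.
\end{proof}

\begin{thm}\label{thm:main}
Let $Y'$ be obtained from $Y$ by a contact surgery of index $1$. Then $X\mapsto X^+$ induces a weak equivalence $\M(Y)\simeq\M(Y')$. That is:
\begin{enumerate}
\item every minimal filling of $Y'$ is isomorphic to $X^+$ for a minimal filling $X$ of $Y$, which is unique up to isomorphism;
\item for every minimal filling $X$ of $Y$, the filling $X^+$ is minimal and $\Symp_c(X)\to\Symp_c(X^+)$ is a weak equivalence.
\end{enumerate}
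\end{thm}

\begin{proof}
Let $X'$ be a minimal filling of $Y'$. It has a belt $e$ by Theorem~\ref{thm:belts}, and $e$ has a collar by Lemma~\ref{lem:collar}. For large $R'$, the collar and the end of $X'$ combine to a symplectic immersion of a neighbourhood of $B\cup\{\tau'\ge R'\}\subset T$ into $X'$. This immersion is proper and injective on that closed set, so it embeds a smaller neighbourhood. By Lemma~\ref{lem:neighbourhood} we obtain a proper symplectic embedding of $\{\tau\ge R\}$ for some $R$, and the image of $\{\tau>R\}$ has compact complement. Since $\{\tau\ge R\}\setminus B=[R,\infty)\times Y$, this makes $X=X'\setminus e(B)$ into a filling of $Y$ with $X^+\cong X'$. It is minimal because $X'$ is.

In view of Lemma~\ref{lem:minimal}, all remaining assertions follow once we show that
\[
\Iso(X_0,X_1)\longrightarrow\Iso(X_0^+,X_1^+)
\]
is a weak equivalence for any two minimal fillings $X_0$ and $X_1$ of $Y$. This includes the claim that the source is non-empty whenever the target is. So let $\varphi_b$, $b\in D^k$, be a family in the target that lies in the source for $b$ near $\partial D^k$. By Lemma~\ref{lem:neighbourhood} we must deform it, relative to a neighbourhood of $\partial D^k$, until all of its members are the identity near $B$.

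The restrictions $\varphi_b|_B$ form a family in $\Belt(X_1^+)$, which is constant at the inclusion near $\partial D^k$. By Lemma~\ref{lem:minimal} and Theorem~\ref{thm:belts}, it can be deformed to the constant family, relative to a neighbourhood of $\partial D^k$. Since $H^1_c(B;\R)=0$, Lemma~\ref{lem:extension}(1) covers this deformation by a family in $\Symp_c(X_1^+)$. After composing with it, we may assume that every $\varphi_b$ is the identity on $B$.

Each $\varphi_b$ now restricts to a collar of the inclusion $B\subset X_1^+$. Put
\[
F_{b,s}=(1-s)\,y+s\,(y\circ\varphi_b^{-1}).
\]
By Lemma~\ref{lem:collar}, the collars $\Phi^{F_{b,s}}$ form a path from the identity to $\varphi_b$ on a small neighbourhood of $B$, and this path is constant for $b$ near $\partial D^k$. Lemma~\ref{lem:extension}(2) gives a family $\psi_{b,s}\in\Symp_c(X_1^+)$ that agrees with it near $B$. The deformation $\psi_{b,s}^{-1}\circ\varphi_b$ starts at $\varphi_b$, is constant near $\partial D^k$, and ends at a family that is the identity near $B$.
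\end{proof}

\begin{rem}
The theorem restricts to \emph{exact} fillings, those for which the Liouville form of the end extends to a global primitive of $\omega$. The obstruction to such an extension lies in $H^2_c(X;\R)$, and it maps to the corresponding obstruction in $H^2_c(X^+;\R)$. This map is an isomorphism, since $H^1_c(B;\R)=H^2_c(B;\R)=0$.
\end{rem}

\begin{rem}
Minimality cannot be dropped. Take $Y=S^3\sqcup S^3$, and blow up a ball of a given size in either the first or the second component of $\R^4\sqcup\R^4$. The two resulting fillings of $Y$ are not isomorphic. They become isomorphic once the handle is attached, because $(\R^4\sqcup\R^4)^+\cong\R^4$, and any two symplectic embeddings of a given closed ball into $\R^4$ differ by an element of $\Symp_c(\R^4)$.
\end{rem}

Every connected tight contact $3$-manifold is a contact connected sum $P_1\sharp\dots\sharp P_n\sharp(S^1\times S^2)^{\sharp g}$, where the $P_i$ are irreducible and $S^1\times S^2$ has its unique tight contact structure; see \cite{Col97} and \cite[\S4.10 and \S4.12]{Gei08}. We call this a \emph{prime decomposition}, and we allow $P_1=S^3$ so that $n\ge1$.

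\begin{cor}\label{cor:prime}
If $Y=P_1\sharp\dots\sharp P_n\sharp(S^1\times S^2)^{\sharp g}$ is a prime decomposition of a connected tight contact $3$-manifold, then $\M(Y)\simeq\M(P_1\sqcup\dots\sqcup P_n)$.
\end{cor}

\begin{proof}
The manifold $Y$ is obtained from $P_1\sqcup\dots\sqcup P_n$ by $n-1+g$ contact surgeries of index $1$.
\end{proof}

\section{Applications to Weinstein manifolds}\label{sec:applications}

We finish by combining Theorem~\ref{thm:main} with two classical results of Gromov and McDuff, for which see \cite{Gro85,McD90} and \cite[\S9.4 and \S9.5]{MS12}: every minimal filling of the standard $S^3$ is isomorphic to $\R^4$, and $\Symp_c(\R^4)$ is weakly contractible.

\subsection{Subcritical manifolds}
Write $Y_g=(S^1\times S^2)^{\sharp g}$, and recall that $X_g$ is the filling of $Y_g$ obtained by attaching $g$ handles to $\R^4$.

\begin{cor}\label{cor:subcritical}
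For all $g\ge0$ the space $\M((S^1\times S^2)^{\sharp g})$ is weakly contractible. In particular, $\Symp_c(X_g)$ is weakly contractible.
\end{cor}

\begin{proof}
Corollary~\ref{cor:prime} gives $\M(Y_g)\simeq\M(S^3)$, which is weakly contractible by the results just quoted.
\end{proof}

Let $\Cont(Y_g)$ be the group of coorientation-preserving contactomorphisms of $Y_g$. Let $\Symp_{\mathrm{cyl}}(X_g)$ be the group of symplectomorphisms of $X_g$ that agree outside a compact set with the lift of such a contactomorphism to the symplectisation. Part (1) below implies that every bundle of contact manifolds with fibre $Y_g$ has a fibrewise filling. Part (2) extends to all $g$ the comparison used by Wang \cite{Wan24} for $g\le1$.

\begin{cor}
For all $g\ge0$ the following maps are weak equivalences:
\begin{enumerate}
\item the homomorphism $\Symp_{\mathrm{cyl}}(X_g)\to\Cont(Y_g)$;
\item the map $\varphi\mapsto\varphi_*\omega$ from $\Diff_c(X_g)$ to the space of symplectic forms on $X_g$ that equal $\omega$ outside a compact set.
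\end{enumerate}
\end{cor}

\begin{proof}
Reparametrising the end by a contactomorphism, or changing the form on a compact set, produces another filling of $Y_g$. It is minimal since $H_2(X_g)=0$, so it is isomorphic to $X_g$ by Corollary~\ref{cor:subcritical}. Hence both maps are surjective. Homotopies of families lift along the first map by cutting off the lifts of contact Hamiltonians. They lift along the second by Moser's argument, since $H^2_c(X_g;\R)=0$. In both cases the fibre is $\Symp_c(X_g)$, which is weakly contractible.
\end{proof}

\subsection{The Alexander method}
Up to a deformation, which does not change the symplectomorphism type of the completion, every Weinstein domain of dimension $4$ is obtained from a subcritical one by attaching $2$-handles along a Legendrian link \cite{CE12}. In the completion, the cocores of these handles extend to disjoint, properly embedded Lagrangian planes.

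\begin{thm}\label{thm:alexander}
Let $X$ be the completion of a connected Weinstein domain of dimension $4$, built from a subcritical domain by attaching $2$-handles, and let $L\subset X$ be the union of their completed cocores. Then the restriction map from $\Symp_c(X)$ to the space $\Lag(L,X)$ of Lagrangian embeddings that agree with the inclusion outside a compact set is injective on $\pi_0$ and an isomorphism on all higher homotopy groups.
\end{thm}

\begin{proof}
As $H^1_c(L;\R)=0$, Lemma~\ref{lem:extension}(1) shows that homotopies of families lift along the restriction map. Its non-empty fibres are the cosets of the subgroup $G\le\Symp_c(X)$ that fixes $L$ pointwise. So it suffices to prove that $G$ is weakly contractible.

Identify a neighbourhood of $L$ with a neighbourhood of the zero section in $T^*L$, and let $m_s$ denote fibrewise multiplication by $s$. For $\varphi\in G$ and $s\in(0,1]$, the map $m_s^{-1}\circ\varphi\circ m_s$ is a symplectic embedding near $L$. The differential of $\varphi$ is the identity on $TL$, and being symplectic it induces the identity on the normal bundle $T^*L$. These embeddings therefore extend smoothly to $s=0$, where they become the identity. Applying Lemma~\ref{lem:extension}(2) as in the proof of Theorem~\ref{thm:main}, we find that $G$ is weakly equivalent to its subgroup of elements that are the identity near $L$. This subgroup is $\Symp_c(X\setminus L)$.

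The Liouville flow preserves $X\setminus L$, and every trajectory in $X\setminus L$ enters the subcritical domain in backward time. So $X\setminus L$ is the completion of the subcritical domain, which is a minimal filling of some $Y_g$. By Corollary~\ref{cor:subcritical}, the group $\Symp_c(X\setminus L)$ is weakly contractible.
\end{proof}

\end{document}
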